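# Word alignments and the NP-hardness of approximating two-machine job shops

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a job shop, every job is a sequence of operations, each of which must run without interruption on a prescribed machine. The goal is to minimize the makespan. In 1999, Schuurman and Woeginger asked for a polynomial-time approximation scheme (PTAS) for two machines, or for a proof that none exists unless P = NP. Mastrolilli and Svensson excluded a PTAS under the stronger assumption that NP has no quasi-polynomial algorithms.

We settle the question under P ≠ NP, with a large explicit gap. For every $\varepsilon>0$, the two-machine job shop is NP-hard to approximate within $3/2-\varepsilon$, even if processing times are written in unary. In contrast, the preemptive version has a randomized approximation algorithm of ratio below $1.45$. The proof goes through an alignment problem between two families of words, one of which has constant size.

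## 1 Introduction

*Shop scheduling* studies how jobs that each visit several machines should share them. In a *job shop*, a job is a sequence of *operations*, and each operation has a machine and a positive integer *length*. A job may visit a machine many times. A *schedule* assigns to every operation a half-open interval of that length in $[0,\infty)$. Operations on the same machine must receive disjoint intervals, and an operation cannot start before the previous operation of its job has ended. The *makespan* is the time at which the last operation ends, and OPT denotes its minimum value. With $m$ machines, the problem is written $Jm\|C_{\max}$.

The *load* of a machine is the total length of its operations, and it is a lower bound on OPT. On two machines, running all operations one after the other is therefore a $2$-approximation. The problem $J2\|C_{\max}$ is polynomial when every job has at most two operations [10], and strongly NP-hard in general [8].

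**Approximation schemes on a fixed number of machines.** Jansen, Solis-Oba and Sviridenko [11] gave a PTAS when both the number of machines and the number of operations per job are constant. In the seventh of their ten open problems on scheduling, Schuurman and Woeginger [14] asked whether the second restriction can be dropped on two machines, or whether this would imply P = NP.

The best result so far is due to Mastrolilli and Svensson [12], who proved that $J2\|C_{\max}$ has no PTAS unless $\mathsf{NP}\subseteq\mathsf{DTIME}(n^{O(\log n)})$. Their reduction has superpolynomial size. As far as we know, a PTAS had not been excluded under P ≠ NP for any fixed number of machines. Our main result does so for all $m\ge 2$.

**Theorem 1.** *Let $\varepsilon>0$. Given an instance of $J2\|C_{\max}$ in which both machines have load $L$, it is NP-hard to distinguish between $\mathrm{OPT}=L$ and $\mathrm{OPT}\ge(3/2-\varepsilon)L$. This holds even if lengths are written in unary and consecutive operations of a job always use different machines.*

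Let us explain the obstacle to a polynomial reduction. Following [12], we use lengths as labels, and we want two operations to run side by side efficiently only when their labels agree. But with $n$ jobs, one long operation can run alongside $n$ short operations taken from different jobs. So two lengths are incompatible only when their ratio exceeds $n$, and an instance of polynomial size has room for only a constant number of such lengths.

We get around this by arranging that almost all the work on one machine comes from a *constant* number of jobs. A constant ratio then gives incompatibility in one of the two directions. We represent a label by one length that increases with the label and one that decreases with it. This yields logarithmically many labels, such that any mismatch wastes half of the work.

This half is the source of the constant $3/2$. We do not know whether the problem remains NP-hard for ratios between $3/2$ and $2$.

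**Preemptive vs. non-preemptive schedules.** If operations may be interrupted, the two-machine problem has a $3/2$-approximation [1]. Bansal, Kimbrel and Sviridenko [2] improved this to a randomized algorithm of ratio less than $1.45$. By Theorem 1, the non-preemptive problem is strictly harder to approximate, unless $\mathsf{NP}\subseteq\mathsf{BPP}$.

**Related work.** When the number of machines is part of the input, polylogarithmic approximations are known [9, 15]. In that setting, Williamson et al. [16] proved NP-hardness for ratios below $5/4$, and Mastrolilli and Svensson [12] did so for every constant ratio. Both reductions use an unbounded number of machines.

Several of our ingredients come from earlier work. From [12] we take the use of short operations to keep different lengths apart, and the encoding of polynomially many objects by logarithmically many lengths. Two-machine schedules were viewed as matchings between words in [2]; see [4] for recent hardness results on exact shuffles and scheduling. Our starting point is the two-prover game for $3$-coloring of Feige, Halldórsson, Kortsarz and Srinivasan [7], whose symmetry we use as in [5, 7].

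## 2 Technical overview of our results

We write $[n]=\{1,\dots,n\}$, and logarithms are in base $2$ unless indicated otherwise. Throughout the paper, $q\ge7$ is a fixed integer that controls the error terms. The degrees of our polynomials depend on $q$.

### 2.1 Word alignment

A *word system* $I$ consists of $K\ge2$ *supply words* $S_1,\dots,S_K$ and $n$ *demand words*, all non-empty, such that:

- no letter occurs in two different supply words; and
- every letter has as many occurrences in the supply words as in the demand words.

The *owner* of a letter is the index of the supply word that contains it. A *position* is an occurrence of a letter in one of the words. The *size* $|I|$ is the number of supply positions, which is also the number of demand positions. In particular $n\le|I|$.

A word is a *shuffle* of a family of words if it can be partitioned into subsequences that spell the members of the family. We say that $I$ is *perfect* if some word is both a shuffle of the supply words and a shuffle of the demand words. Substituting a non-empty word for each letter preserves the existence of such a common shuffle.

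To measure how far a system is from being perfect, we let letters be divided. A *link* consists of a supply position, a demand position and a positive real *weight*. An *alignment* is a finite sequence of links such that:

- **(A1)** if a position $y$ is strictly before a position $y'$ in the same word, then every link at $y$ comes before every link at $y'$;
- **(A2)** the links at any one position have total weight at most $1$.

Every subsequence of an alignment is an alignment. A link is *exact* if its two positions carry the same letter, and an alignment is *exact* if all its links are. We define $\mathrm{val}(I)$ as the supremum of the total weight of an exact alignment, divided by $|I|$. A perfect system has value $1$.

> **Gap Alignment**$(K,\eta)$
> **Input:** A word system $I$ with $K$ supply words.
> **Output:** Yes if $I$ is perfect, and No if $\mathrm{val}(I)\le\eta$.

A constant number of supply words is enough to obtain an arbitrarily large gap.

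**Theorem 2.** *Gap Alignment$(q^q,6/q)$ is NP-hard.*

The proof is given in Appendix A.

### 2.2 Consequences for job shops

We go from words to schedules in two steps, both proved in Section 3. The first one makes the alphabet logarithmic.

**Lemma 3.** *There is a constant $\kappa=\kappa(q)$ and a polynomial-time algorithm that transforms a word system $I$ into a word system $I'$ with the same number of supply words, such that:*

- *every supply word of $I'$ has at most $\kappa\log|I'|$ distinct letters;*
- *if $I$ is perfect, then so is $I'$;*
- *$\mathrm{val}(I')\le\mathrm{val}(I)+2/q$.*

The second one represents these letters by lengths.

**Lemma 4.** *Fix $K$ and $\kappa$. Let $I$ be a word system with $K$ supply words, each having at most $\kappa\log|I|$ distinct letters. One can construct in polynomial time an instance of $J2\|C_{\max}$, with lengths in unary and jobs alternating between the machines, such that:*

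- *both machines have the same load $L$;*
- *if $I$ is perfect, then $\mathrm{OPT}=L$;*
- *$\mathrm{OPT}\ge(3/2-\mathrm{val}(I)-5/q)\,L$.*

*Proof of Theorem 1.* Choose $q\ge\max(7,13/\varepsilon)$. Take an instance of Gap Alignment$(q^q,6/q)$ and apply Lemma 3, then Lemma 4. A perfect system gives $\mathrm{OPT}=L$. A system of value at most $6/q$ becomes a system of value at most $8/q$, which gives $\mathrm{OPT}\ge(3/2-13/q)L$. We conclude by Theorem 2. ∎

## 3 From words to schedules

### 3.1 A stretching lemma

Both reductions replace letters by patterns, in such a way that two different patterns fit each other only partially. A demand pattern might still be served in full by taking different parts from different supply patterns. Repeating every letter makes this rare.

Let $I$ be a word system with $n$ demand words. The *stretched system* $\hat I$ is obtained by replacing every position with a *run* of $qn$ copies of its letter. Thus $|\hat I|=qn|I|$, and $\hat I$ is perfect whenever $I$ is.

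**Lemma 5.** *Let $\theta\ge0$ and let $\mathcal A$ be an alignment of $\hat I$ such that:*

- *(a) the two letters of every link have the same owner;*
- *(b) for every demand position $y$ and every letter $x$ other than the letter of $y$, the links between $y$ and positions carrying $x$ have total weight at most $\theta$.*

*Then $\mathcal A$ has total weight at most $(\mathrm{val}(I)+\theta+1/q)\,|\hat I|$.*

*Proof.* Keep the exact links, contract each run to the position of $I$ it comes from, and divide the weights by $qn$. The result is an exact alignment of $I$. Hence the exact links of $\mathcal A$ weigh at most $\mathrm{val}(I)|\hat I|$.

Call a demand position of $\hat I$ *mixed* if its links reach at least two different supply runs. By (a), these runs lie in the same supply word.

Fix a demand word and an index $i$, and list in order the links between that word and the $i$-th supply word. By (A1), the links at a given demand position are consecutive in this list. Also by (A1), the supply run changes fewer than $|S_i|$ times along the list, where $S_i$ is the $i$-th supply word of $I$. For each mixed position in the list, one of these changes occurs between two of its own links. Summing over all demand words and all $i$, there are at most $n|I|=|\hat I|/q$ mixed positions. By (A2), their links weigh at most $|\hat I|/q$.

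The links at any other demand position reach a single run, and hence a single letter. By (b), the inexact links at such a position weigh at most $\theta$. These positions contribute at most $\theta|\hat I|$ of inexact weight, and the three bounds add up to the statement. ∎

### 3.2 Reducing the alphabet (Proof of Lemma 3)

Let $t=\lceil\log|I|\rceil$ and $b=2^{q+1}$. We use the greedy Gilbert–Varshamov construction in $[b]^{qt}$. The number of vectors that agree with a given vector in at least $t$ coordinates is at most
$$\binom{qt}{t}b^{qt-t}\le 2^{qt}b^{-t}b^{qt}=2^{-t}b^{qt}.$$
We can therefore greedily choose $2^t\ge|I|$ vectors, any two of which agree in fewer than $t$ coordinates. This takes polynomial time because $b^{qt}=|I|^{O(q^2)}$.

Assign a different chosen vector $(x_1,\dots,x_{qt})$ to each letter $x$. If $x$ has owner $i$, let
$$w(x)=(i,1,x_1)\,(i,2,x_2)\cdots(i,qt,x_{qt}),$$
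a word whose letters are triples. We obtain $I'$ from $\hat I$ by substituting $w(x)$ for each letter $x$.

Then $I'$ is a word system of size $qt|\hat I|$, and it is perfect if $I$ is. Each supply word has at most $qtb\le 2qb\log|I'|$ distinct letters, so we can take $\kappa=2qb$.

Now consider an exact alignment of $I'$. Contract each factor $w(x)$ to the position of $\hat I$ it comes from, and divide the weights by $qt$. This gives an alignment of $\hat I$. It satisfies condition (a) of Lemma 5, since equal triples have the same first entry.

Let $y$ be a demand position of $\hat I$ with letter $x'$, and let $x\neq x'$. Fewer than $t$ positions of $w(x')$ carry a letter that occurs in $w(x)$. So the links between $y$ and positions carrying $x$ weigh at most $t/(qt)$, and (b) holds with $\theta=1/q$. By Lemma 5, the original alignment has weight at most
$$qt\,(\mathrm{val}(I)+2/q)\,|\hat I|=(\mathrm{val}(I)+2/q)\,|I'|.\qquad∎$$

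### 3.3 Encoding letters by lengths (Proof of Lemma 4)

Let $n$ be the number of demand words, and set
$$Q=\lfloor\kappa\log|I|\rfloor,\qquad \rho=qK,\qquad H=Q+\lceil\log_\rho(qn)\rceil,\qquad Z=\rho^{2KH}.$$
Since $\rho$ and $K$ are constants and $H=O(\log|I|)$, the integer $Z$ is polynomial in $|I|$.

Rename the letters of $S_i$ as pairs $(i,f)$ with $f\in[Q]$. The letter $(i,f)$ has a *rising* length and a *falling* length:
$$p^+(i,f)=\rho^{(2i-2)H+f},\qquad p^-(i,f)=\rho^{(2i-1)H+Q+1-f}.$$
These are powers of $\rho$ that are at least $\rho$ and divide $Z$. They fall into $2K$ *classes*, one for each owner and sign. The exponents in the $j$-th class, for $0\le j<2K$, lie between $jH+1$ and $jH+Q$. Hence two lengths from different classes have ratio at least $\rho^{H-Q+1}\ge qn$.

The *pattern* of the letter $(i,f)$ consists of $Z/p^+(i,f)$ operations of length $p^+(i,f)$, followed by $Z/p^-(i,f)$ operations of length $p^-(i,f)$. We call these operations *long*. Each of the two halves of a pattern has total length $Z$.

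Let $A$ and $B$ be the machines. Every word of the stretched system $\hat I$ becomes a job, as follows:

- each position is replaced by the pattern of its letter;
- long operations run on $A$ for supply jobs, and on $B$ for demand jobs;
- after each long operation we insert a *separator*, which is an operation of length $1$ on the other machine.

The long operations on each machine have total length $W=2Z|\hat I|$. Since each letter occurs equally often on both sides, the two machines receive the same number of separators, and this number is at most $W/\rho$. So they have the same load $L$, and
$$W\le L\le(1+1/q)W. \tag{1}$$
In particular, the instance can be written in unary in polynomial time.

**Claim 6.** *If $I$ is perfect, then $\mathrm{OPT}=L$.*

*Proof.* Read a common shuffle of $\hat I$ from left to right. Each of its letters designates the next position of one supply word and the next position of one demand word. These two positions have the same pattern. For each length in this pattern, we run the two long operations simultaneously, and then their two separators simultaneously. Every job is processed in order, and no machine is ever idle. ◁

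We now fix an arbitrary schedule. In what follows, $\alpha$ denotes a long operation of a supply job and $\beta$ a long operation of a demand job. Their lengths are $|\alpha|$ and $|\beta|$. The *overlap* of $\alpha$ and $\beta$ is the length of the intersection of their intervals, and they *meet* if it is positive. Let $\Omega$ be the sum of all overlaps. Some long operation is running during a total time of $2W-\Omega$, so
$$\text{the makespan is at least } 2W-\Omega. \tag{2}$$

**Claim 7.** *A long operation meets at most one long operation of each job.*

*Proof.* Suppose that $\alpha$ meets $\beta$ and $\beta'$, where $\beta$ precedes $\beta'$ in the same job. Then $\alpha$ starts before $\beta$ ends, and ends after $\beta'$ starts. The separator following $\beta$ thus runs during $\alpha$. This is impossible, as both use machine $A$. The argument for machine $B$ is symmetric. ◁

Call a meeting pair *good* if $|\beta|\le|\alpha|<qn|\beta|$. The two lengths of a good pair lie in the same class.

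**Claim 8.** *The pairs that are not good have total overlap at most $2W/q$.*

*Proof.* If $|\alpha|<|\beta|$, then $|\alpha|\le|\beta|/\rho$. By Claim 7, a given $\beta$ meets at most $K$ operations $\alpha$. Its overlap with shorter ones is therefore at most $K|\beta|/\rho=|\beta|/q$. These overlaps sum to at most $W/q$.

Similarly, a given $\alpha$ meets at most $n$ operations $\beta$. Its overlap with those of length at most $|\alpha|/(qn)$ is at most $|\alpha|/q$. These overlaps also sum to at most $W/q$. ◁

**Claim 9.** *The good pairs have total overlap at most $(\mathrm{val}(I)+1/2+1/q)W$.*

*Proof.* The intersections of distinct meeting pairs are disjoint intervals, so we can list the good pairs chronologically. Replace each good pair by a link between the two positions of $\hat I$ whose patterns contain its operations. The weight of this link is the overlap divided by $2Z$.

Condition (A1) holds because jobs are processed in order, and (A2) holds because a pattern has total length $2Z$. So we have an alignment of $\hat I$. It satisfies condition (a) of Lemma 5, since a class determines an owner.

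To check (b), let $y$ be a demand position with letter $(i,f)$, and let $f'\ne f$. Consider the good pairs in which $\beta$ comes from $y$ and $\alpha$ comes from a position carrying $(i,f')$. In such a pair, both lengths are rising or both are falling, and $|\beta|\le|\alpha|$.

- If $f'<f$, then $p^+(i,f')<p^+(i,f)$, so both lengths must be falling.
- If $f'>f$, then $p^-(i,f')<p^-(i,f)$, so both lengths must be rising.

In either case only one half of the pattern of $y$ is involved, and these pairs have total overlap at most $Z$. Thus (b) holds with $\theta=1/2$. The claim follows from Lemma 5 after multiplying by $2Z$. ◁

By (2) and Claims 8 and 9, the makespan is at least $(3/2-\mathrm{val}(I)-3/q)W$. By (1), we have $0\le L-W\le L/q$. The makespan is therefore at least $(3/2-\mathrm{val}(I)-5/q)L$, which proves Lemma 4. ∎

## A Hardness of word alignment (Proof of Theorem 2)

### A.1 Preliminaries

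We need one external result. Let $G=(U,E)$ be a $5$-regular graph and let $\ell\ge1$. A *label* of a tuple $e\in E^\ell$ gives, separately for each coordinate, two different colors of $[3]$ to the ends of the edge in that coordinate. Every tuple has $6^\ell$ labels.

A tuple $u\in U^\ell$ is *incident* with $e$ if, in each coordinate, the vertex of $u$ is an end of the edge of $e$. A label $a$ of $e$ then induces a vector of colors $\pi_{e,u}(a)\in[3]^\ell$ on $u$. Let $\omega_\ell(G)$ be the maximum of
$$\Pr\big[\pi_{e,u}(\varphi(e))=\psi(u)\big]$$
over all labelings $\varphi$ of $E^\ell$ and all maps $\psi:U^\ell\to[3]^\ell$, where $(e,u)$ is a uniformly random incident pair.

The following statement combines [7, Proposition 15] with the parallel repetition theorem [13]; see [5, Section 2].

**Theorem 10 ([7, 13]).** *For every $\gamma>0$ there is an integer $\ell$ such that, given a $5$-regular graph $G$, it is NP-hard to distinguish whether $G$ is $3$-colorable or $\omega_\ell(G)\le\gamma$.*

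### A.2 An agreement problem

An *agreement instance* with parameters $k,d$ has a set $V$ of variables, each with label set $[d]$, and $M$ constraints. Constraint $g\in[M]$ consists of $k$ distinct variables $v_{g,1},\dots,v_{g,k}$ and of maps $h_{g,1},\dots,h_{g,k}:[d]\to[q]$. The elements of $[q]$ are called *modes*. Every variable occurs in some constraint. A labeling $\varphi:V\to[d]$ *satisfies* $g$ if the mode $h_{g,j}(\varphi(v_{g,j}))$ is the same for all $j$.

A *list assignment* $\Lambda$ gives a possibly empty set $\Lambda(v)\subseteq[d]$ to every variable. We let
$$N_{g,\mu}(\Lambda)=\big|\{(j,a):a\in\Lambda(v_{g,j}),\ h_{g,j}(a)=\mu\}\big|,\qquad N_g(\Lambda)=\sum_{j=1}^k|\Lambda(v_{g,j})|.$$

**Lemma 11.** *For every $\delta>0$ there are $k$ and $d$ such that it is NP-hard to distinguish between the following two cases for agreement instances with parameters $k,d$.*

- ***(Yes)*** *There are labelings $\varphi_1,\dots,\varphi_d$, each satisfying all constraints, such that for every variable $v$ and label $a$, exactly one index $c$ has $\varphi_c(v)=a$.*
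- ***(No)*** *Every list assignment $\Lambda$ whose lists have size at most $q$ satisfies*
$$\sum_{g}\max_\mu N_{g,\mu}(\Lambda)\le\frac1q\sum_gN_g(\Lambda)+\delta kM.$$

*Proof.* Choose $k\ge2q^2/\delta^2$ and $\gamma=\delta^2/(2q^2)$. Let $\ell$ be given by Theorem 10, and let $d=6^\ell$.

Given $G$, the variables are the pairs $(e,j)\in E^\ell\times[k]$. We identify the label set $[d]$ of $(e,j)$ with the set of labels of $e$. There is one constraint $g$ for every choice of a tuple $u\in U^\ell$, tuples $e_1,\dots,e_k\in E^\ell$ incident with $u$, and a map $z:[3]^\ell\to[q]$. It is defined by
$$v_{g,j}=(e_j,j),\qquad h_{g,j}=z\circ\pi_{e_j,u}.$$
The maps $z$ play the role of Feige's partition systems [6]. There are $|U|^\ell5^{\ell k}q^{3^\ell}$ constraints, a polynomial number.

Suppose that $\chi$ is a proper $3$-coloring of $G$. For every $\ell$-tuple of permutations of $[3]$, label all variables using $\chi$, with the colors in each coordinate permuted by the corresponding permutation. In any constraint, the $k$ labels induce the same colors on $u$, so the constraint is satisfied. Exactly one permutation of $[3]$ maps a given ordered pair of distinct colors to another given one. Hence these $d$ labelings use each label of each variable exactly once, and (Yes) holds.

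Suppose now that $\omega_\ell(G)\le\gamma$, and let $\Lambda$ have lists of size at most $q$. Choose a constraint $g$ uniformly at random. Since $G$ is regular, $u$ is uniform, and given $u$ the tuples $e_j$ are independent and uniform among those incident with $u$. The map $z$ is uniform and independent of the rest.

For $b\in[3]^\ell$, let $n_b$ be the number of pairs $(j,a)$ with $a\in\Lambda(e_j,j)$ and $\pi_{e_j,u}(a)=b$. Then $N_g=\sum_b n_b$ and $N_{g,\mu}=\sum_{b:z(b)=\mu}n_b$. Over the choice of $z$ alone, $N_{g,\mu}$ has mean $N_g/q$ and variance at most $\frac1q\sum_bn_b^2$. By Jensen's inequality,
$$\mathbb E\Big[\max_\mu N_{g,\mu}-\frac{N_g}q\Big]\le\Big(\mathbb E\sum_\mu\Big(N_{g,\mu}-\frac{N_g}q\Big)^2\Big)^{1/2}\le\Big(\mathbb E\sum_bn_b^2\Big)^{1/2}. \tag{3}$$

The sum $\sum_bn_b^2$ counts the ordered pairs $\big((j,a),(j',a')\big)$ of list entries that induce the same colors on $u$. At most $kq^2$ of them have $j=j'$.

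To count the others, choose labelings $\lambda_1,\dots,\lambda_q$ with $\Lambda(v)\subseteq\{\lambda_1(v),\dots,\lambda_q(v)\}$ for every $v$. For $j\ne j'$ and $s,s'\in[q]$, we have
$$\Pr\big[\pi_{e_j,u}(\lambda_s(e_j,j))=\pi_{e_{j'},u}(\lambda_{s'}(e_{j'},j'))\big]\le\gamma.$$
Indeed, let $\varphi(e)=\lambda_s(e,j)$. For each $u$, pick a random tuple $e'$ incident with $u$ and let $\psi(u)=\pi_{e',u}(\lambda_{s'}(e',j'))$. The probability above is the expected success probability of $(\varphi,\psi)$, which is at most $\omega_\ell(G)$.

It follows that $\mathbb E\sum_bn_b^2\le kq^2+k^2q^2\gamma\le\delta^2k^2$. Multiplying (3) by $M$ gives (No). ∎

### A.3 From agreement to alignment

Let $K=q^q$ and identify $[K]$ with $[q]^q$. For each mode $\mu$ we define a linear order $\prec_\mu$ on $[K]$, by reversing one coordinate of the lexicographic order (see [3] for constructions of this kind). Two vectors are compared at the first coordinate where they differ. The one with the smaller entry comes first, unless this coordinate is $\mu$, in which case it comes last.

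**Lemma 12.** *If $\mu\neq\nu$ and the orders $\prec_\mu$ and $\prec_\nu$ coincide on a set $Y$, then $|Y|\le K/q^2$.*

*Proof.* Two distinct vectors that agree outside the coordinates $\mu$ and $\nu$ are ordered oppositely by $\prec_\mu$ and $\prec_\nu$. So an element of $Y$ is determined by its other $q-2$ coordinates. ∎

Apply Lemma 11 with $\delta=1/(qK)$ to obtain $k$ and $d$, and set $T=q^2$ and $R=qKd$. Given an agreement instance, we build a word system $I$ with one letter $x(r,g,j,i)$ for every $r\in[R]$, $g\in[M]$, $j\in[k]$ and $i\in[K]$. Products below denote concatenation, in increasing order of the index.

- **Supply words.** The *block* $F(r,g,i)$ is the word $\big(x(r,g,1,i)\cdots x(r,g,k,i)\big)^T$. Its $T$ repeated factors are called *cells*. For $i\in[K]$, we let
$$S_i=\Big(\prod_{r=1}^R\prod_{g=1}^MF(r,g,i)\Big)^d.$$
The $d$ repeated factors of $S_i$ are called *passes*.

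- **Demand words.** The *request* $C(r,g,j,\mu)$ of mode $\mu$ is the concatenation of the words $x(r,g,j,i)^T$, where $i$ runs through $[K]$ in the order $\prec_\mu$. For each variable $v$ and label $a$, we let
$$D_{v,a}=\prod_{r=1}^R\ \prod_{g\text{ containing }v}C\big(r,g,j,h_{g,j}(a)\big),$$
where $j$ is the unique index with $v_{g,j}=v$. The factor of $D_{v,a}$ with a given $r$ is its $r$-th *round*. All rounds of $D_{v,a}$ have the same length.

The letter $x(r,g,j,i)$ has owner $i$ and occurs $dT$ times on each side. So $I$ is a word system with $K$ supply words, and
$$|I|=dRMkKT. \tag{4}$$
Since $d,R,k,K,T$ are constants, $I$ can be built in polynomial time.

Informally, each pass serves one labeling. For each constraint, the supply words offer their $K$ blocks in some order, and this order can suit the requests of essentially one mode. A demand word may cheat by moving from one pass to another, but it can do so in only a few of its rounds. We start with the easy direction.

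**Lemma 13.** *In case (Yes), the system $I$ is perfect.*

*Proof.* Go through the triples $(c,r,g)\in[d]\times[R]\times[M]$ in lexicographic order. Let $\mu$ be the common mode that $\varphi_c$ gives to the variables of $g$, and write down the blocks $F(r,g,i)$, for $i\in[K]$, in the order $\prec_\mu$. In the resulting word, the letters with owner $i$ spell $S_i$. So this word is a shuffle of the supply words.

Give every letter $x(r,g,j,i)$ written for the triple $(c,r,g)$ to the demand word $D_{v,\varphi_c(v)}$, where $v=v_{g,j}$. The word $D_{v,a}$ receives letters only for the unique $c$ with $\varphi_c(v)=a$. For this $c$, for every $r$, and for every $g$ containing $v$, it receives exactly the request $C(r,g,j,h_{g,j}(a))$. So the same word is a shuffle of the demand words. ∎

**Lemma 14.** *In case (No), we have $\mathrm{val}(I)\le6/q$.*

*Proof.* Consider an exact alignment. Cut it just before every link whose supply position lies in a later pass than that of the previous link on the same supply word. The resulting pieces are called *phases*. By (A1) there are at most $K(d-1)$ cuts, and hence at most $Kd$ phases. Within a phase, the links on each supply word lie in a single pass.

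A round of a demand word is *split* if it has links in two different phases. By (A1), a given cut separates two links of at most one round of each demand word. So at most $Kd=R/q$ rounds of each demand word are split, and the links of split rounds weigh at most $|I|/q$ in total. We discard these links, and show that the remaining ones weigh at most $5|I|/q$.

For a phase $p$ and an index $r$, let $\Lambda_{p,r}(v)$ be the set of labels $a$ such that the $r$-th round of $D_{v,a}$ has a remaining link in phase $p$. For fixed $r$ and $v$, these sets are pairwise disjoint. Hence, for all $r$ and $g$,
$$\sum_pN_g(\Lambda_{p,r})\le kd. \tag{5}$$
Let $\Lambda'_{p,r}$ be obtained from $\Lambda_{p,r}$ by emptying every list of size more than $q$.

Fix $p$, $r$ and $g$. Until inequality (6), we only consider the remaining links of phase $p$ whose letters have the form $x(r,g,\cdot,\cdot)$. Let $w(p,r,g)$ be their total weight. Their supply positions lie in one copy of each block $F(r,g,i)$, and these copies contain $KT$ cells altogether. Their demand positions lie in requests indexed by the pairs $(j,a)$ with $a\in\Lambda_{p,r}(v_{g,j})$. Here the request $(j,a)$ belongs to $D_{v_{g,j},a}$ and has mode $h_{g,j}(a)$.

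For each $j$, a cell contains exactly one position with a letter $x(r,g,j,\cdot)$. By (A2), we get:

- **(i)** the requests with a given index $j$ together receive weight at most $KT$;
- **(ii)** the weight received by a request is at most the number of cells linked to it.

For each mode $\mu$, consider the requests of mode $\mu$ that come from $\Lambda'_{p,r}$. Select one that is linked to the largest number of cells, and let $X_\mu$ be the set of these cells. If there is no such request, let $X_\mu=\emptyset$.

**Claim 15.** $\sum_\mu|X_\mu|\le2KT$.

*Proof.* Fix $\mu\ne\nu$. Let $Y$ be the set of indices $i$ such that $X_\mu\cap X_\nu$ contains at least two cells of the block $F(r,g,i)$. We show that $\prec_\mu$ and $\prec_\nu$ coincide on $Y$.

Suppose that $i,i'\in Y$ satisfy $i\prec_\mu i'$ and $i'\prec_\nu i$. Take two common cells $\xi_1,\xi_2$ in block $i$, with $\xi_1$ before $\xi_2$. Take $\xi_1',\xi_2'$ likewise in block $i'$. Write $[\mu,\xi]$ for a link between the selected request of mode $\mu$ and the cell $\xi$, and similarly for $\nu$. By (A1):

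- $[\mu,\xi_2]$ comes before $[\mu,\xi_1']$, since $i\prec_\mu i'$;
- $[\mu,\xi_1']$ comes before $[\nu,\xi_2']$, by the order of $S_{i'}$;
- $[\nu,\xi_2']$ comes before $[\nu,\xi_1]$, since $i'\prec_\nu i$;
- $[\nu,\xi_1]$ comes before $[\mu,\xi_2]$, by the order of $S_i$.

This cycle is a contradiction. Lemma 12 now gives $|Y|\le K/q^2$. Since $T=q^2$, we obtain
$$|X_\mu\cap X_\nu|\le T|Y|+K\le2KT/q^2.$$
Therefore
$$\sum_\mu|X_\mu|\le\Big|\bigcup_\mu X_\mu\Big|+\sum_{\mu<\nu}|X_\mu\cap X_\nu|\le KT+\binom q2\frac{2KT}{q^2}\le2KT.\qquad◁$$

At most $N_g(\Lambda_{p,r})/q$ indices $j$ have a list of size more than $q$, and by (i) each contributes at most $KT$. By (ii), the other requests contribute at most $\sum_\mu N_{g,\mu}(\Lambda'_{p,r})\,|X_\mu|$. With Claim 15, this yields
$$w(p,r,g)\le KT\Big(\frac1qN_g(\Lambda_{p,r})+2\max_\mu N_{g,\mu}(\Lambda'_{p,r})\Big). \tag{6}$$

We sum (6) over $g$ and apply (No) to $\Lambda'_{p,r}$. Since $N_g(\Lambda'_{p,r})\le N_g(\Lambda_{p,r})$, we get
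$$\sum_gw(p,r,g)\le KT\Big(\frac3q\sum_gN_g(\Lambda_{p,r})+2\delta kM\Big).$$
Finally, we sum over the at most $Kd$ phases and the $R$ values of $r$. Using (4), (5) and $\delta=1/(qK)$,
$$\sum_{p,r,g}w(p,r,g)\le RKT\Big(\frac3q\,kdM+2\delta kM\cdot Kd\Big)=\frac5q\,|I|.$$
Together with the discarded links, the alignment has weight at most $6|I|/q$. ∎

Theorem 2 follows from Lemmas 11, 13 and 14.
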